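\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\subsection}[1]{\vspace{3mm}\refstepcounter{subsection}\noindent{\bf \thesubsection. #1.} }
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Osh}{\mathcal{O}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Ver}{\mathsf{V}}
\newcommand{\Har}{\mathsf{H}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Approximation constants are controlled by rational curves}
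\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x$ be an algebraic point of a polarized projective variety $(X,L)$, and let $\rho_x(L)$ be the infimum of the ratio of degree to multiplicity over all branches at $x$ of rational curves. We prove that the approximation constant of McKinnon-Roth satisfies $\alpha_x(L)\geq\frac12\rho_x(L)$, and that the factor $\frac12$ is sharp. In this sense McKinnon's conjecture holds, up to a factor of $2$ and a finite extension of the ground field, in every dimension and for arbitrary singularities. The bound is a case of a Roth type theorem for closed subschemes which has no exceptional set. Our results are unconditional over function fields of characteristic zero. Over number fields we deduce them from Vojta's Main Conjecture, proofs of which have recently been announced.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

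Roth's theorem bounds the quality of rational approximations on the projective line. We show here that no projective variety admits better approximations than Roth's bound would allow on the rational curves that it contains.

Throughout, $\KK$ is either a number field or a \emph{function field}. By the latter we mean $\KK=\kk(B)$, where $\kk$ is algebraically closed of characteristic zero and $B$ is an irreducible projective variety over $\kk$, of positive dimension and non-singular in codimension $1$.

\subsection{Motivation}\label{motivation}
Let $X$ be a projective variety over $\KK$, let $L$ be an ample line bundle, let $x\in X(\overline{\KK})$, and fix a place of $\KK$. The approximation constant $\alpha_x(L)$ measures how fast the heights of $\KK$-points must grow as they approach $x$. It was studied over number fields by McKinnon \cite{McKinnon} and McKinnon-Roth \cite{MR}, and over function fields by Grieve \cite{Grieve}. The basic general result is
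\begin{equation}\label{seshadri}
\alpha_x(L)\geq\tfrac12\epsilon_x(L),
\end{equation}
where $\epsilon_x(L)$ is the Seshadri constant; see \cite[Theorem 6.3]{MR} and \cite[Corollary 1.2]{Grieve}.

The Seshadri constant takes account of all curves through $x$, although only the rational ones should matter. Indeed McKinnon's conjecture, in the form recorded in \cite[\S 1.1]{Grieve}, predicts that a finite $\alpha_x(L)$ is computed on a rational curve through $x$. The constant of such a curve has the form $d/(r\mu)$, where $d$ is the degree, $\mu$ is the multiplicity of a branch at $x$, and $r\in\{1,2\}$ depends on the field of definition of that branch \cite[Theorem 2.16]{MR}. The conjecture therefore predicts that \eqref{seshadri} remains true when $\epsilon_x(L)$ is replaced by
$$\rho_x(L)=\inf\left\{\frac{\deg\phi^*L}{\ord_0\phi^{-1}(x)} : \phi\colon\PP^1_{\overline{\KK}}\to X_{\overline{\KK}}\text{ non-constant},\ \phi(0)=x\right\}\in[\epsilon_x(L),\infty].$$
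We prove this prediction. The conjecture itself, in the generality just quoted, is too strong; see \S\ref{ex2}.

Earlier work in this direction treats special classes of varieties. Assuming Vojta's conjecture, McKinnon-Satriano \cite{MS} study split toric varieties and Lehmann-McKinnon-Satriano \cite{LMS} study surfaces, in both cases by the minimal model program. It is also known that Vojta's conjecture, combined with \cite{BDPP}, produces \emph{some} rational curve through $x$ when $\alpha_x(L)<\infty$. The obstacle to a quantitative statement is that good approximations may accumulate on a subvariety of unknown degree which is arbitrarily singular at $x$, even if $X$ is smooth. One then has to construct rational curves with a highly singular branch at $x$, and the usual bend-and-break estimates do not provide these.

\subsection{Statement of results and outline of their proof}\label{results}
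We say that \emph{Vojta's inequality holds over $\KK$} if the following is true. Let $Y$ be a smooth geometrically irreducible projective variety over $\KK$, let $E$ be a reduced simple normal crossings divisor, $A$ an ample divisor, $S$ a finite set of places and $\epsilon>0$. Then
\begin{equation}\label{vojta}
m_S(E,y)+h_{K_Y}(y)\leq\epsilon h_A(y)+O(1)
\end{equation}
for all $y\in Y(\KK)$ outside a proper closed subset. (The notation is recalled in \S\ref{prelim}.)

Over number fields this is the Main Conjecture of \cite{Vojta87}. Proofs were announced in December 2026 by OpenAI and by Alp\"oge and a collaborator; see \cite[\S 1]{GHX1}. We have not checked those proofs, and so we keep \eqref{vojta} as a hypothesis over number fields. Over function fields we give a complete proof in \S\ref{witt}.

For a closed subscheme $Z\subseteq X$, define the \emph{contact constant}
$$\sigma_Z(L)=\sup\left\{\frac{\ord_0\phi^{-1}(Z)}{\deg\phi^*L} : \phi\colon\PP^1_{\overline{\KK}}\to X_{\overline{\KK}}\text{ non-constant}\right\}.$$
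It is $0$ if no rational curve meets $Z$, and it is $\infty$ if $Z$ contains a rational curve. Our main result is:

\begin{theorem}\label{main}
Let $\KK$ be a function field, or a number field over which Vojta's inequality holds. Let $X$ be a projective variety over $\KK$, $L$ an ample line bundle, $Z\subseteq X$ a closed subscheme containing no rational curve over $\overline{\KK}$, and $S$ a finite set of places. Then, for every $\epsilon>0$,
$$m_S(Z,y)\leq\bigl(2\sigma_Z(L)+\epsilon\bigr)h_L(y)+O(1)$$
for all $y\in X(\KK)\setminus Z$.
\end{theorem}

There is no exceptional set, and the constant $2$ depends neither on the dimension nor on the singularities of $X$ and $Z$. For $X=\PP^1$ the statement is Roth's theorem. For an abelian variety we have $\sigma_Z(L)=0$, and the statement is that of Faltings' approximation theorem \cite{Faltings}. The hypothesis on $Z$ cannot be removed by discarding the curves inside $Z$ from the supremum; see \S\ref{ex3}.

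\begin{corollary}\label{cor1}
For $\KK$, $X$ and $L$ as in Theorem \ref{main}, every place and every $x\in X(\overline{\KK})$,
$$\alpha_x(L)\geq\tfrac12\rho_x(L).$$
\end{corollary}

Equality occurs in every dimension (\S\ref{ex1}). Once field extensions are allowed there is also an upper bound, and geometry then determines the approximation constant up to the gap between the exponents $1$ and $2$ on the line.

\begin{corollary}\label{cor2}
Let $\KK$ be the function field of a curve, or a number field such that Vojta's inequality holds over its finite extensions. Let $\alpha_{x,\FF}(L)$ denote the approximation constant over $\FF$. Then
$$\tfrac12\rho_x(L)\leq\inf_{[\FF:\KK]<\infty}\alpha_{x,\FF}(L)\leq\rho_x(L).$$
\end{corollary}

We do not assert that the rational curves in question are defined over $\KK$, nor that the infimum defining $\rho_x(L)$ is attained.

The new ingredient is the following unconditional bend-and-break inequality, which keeps track of the contact of a single branch.

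\begin{theorem}\label{geometric}
Let $X$, $L$ and $Z$ be as above, but over an algebraically closed field of characteristic zero. Let $\pi\colon Y\to X$ be a morphism from a smooth irreducible projective variety such that $\pi^{-1}(Z)=\sum_j\mu_jE_j$ is a divisor, with $\sum_jE_j$ a reduced simple normal crossings divisor. Let $f\colon C\to Y$ be a morphism from a smooth irreducible projective curve whose image is contained neither in $\pi^{-1}(Z)$ nor in the ramification locus of $\pi$. If $\theta_j\in[0,1]\cap\QQ$ and
$$\deg f^*\Bigl(K_Y+\sum_j\theta_jE_j\Bigr)<0,$$
then
$$\sum_j\theta_j\mu_j\deg f^*E_j\leq2\sigma_Z(L)\deg f^*\pi^*L.$$
\end{theorem}

To prove Theorem \ref{geometric} we construct, in \S\ref{jets}, a family of rational curves along a cover of $C$ which is forced to collapse at the points of $C$ lying over $Z$. In \S\ref{local} we show that each collapse makes a resultant vanish, to an order which is bounded below in terms of $\sigma_Z(L)$. The product formula then gives the inequality. The factor $2$ appears because the resultant of two forms of degree $e$ has degree $2e$. In \S\ref{proofs} we attach a movable curve class to a sequence violating Theorem \ref{main}, and use \eqref{vojta} to verify the hypothesis of Theorem \ref{geometric}. Examples and a complement for smooth points are in \S\ref{examples}.

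Several ideas are borrowed. Theorem \ref{geometric} descends from the estimate of Miyaoka-Mori \cite{MM}. The gain of a factor $\log k$ from jets of order $k$ goes back to Green-Griffiths and Demailly \cite{Demailly}. The device of turning a finite jet into an exact polynomial map comes from a recent characteristic zero proof of the Miyaoka-Mori criterion, which we know from its description in \cite[\S 1.6]{GHX3}. Finally, we claim no novelty for \S\ref{witt}. The use of Witt jets to confine curves to a hypersurface of bounded degree is due to OpenAI, and is reported in \cite[\S 1]{GHX1} and \cite[\S 1.4]{GHX2}. As we know that work only through these accounts, we prove in full the version that we need.

\section{Preliminaries: Heights, proximity functions, and curve classes}\label{prelim}

\subsection{Heights and proximity functions}\label{heights}
Absolute values are normalized so that the product formula holds, and heights are logarithmic. If $\KK=\kk(B)$, we fix a projective embedding of $B$; the places are the prime divisors $\mathfrak p\subseteq B$, and $-\log|g|_{\mathfrak p}=\ord_{\mathfrak p}(g)\deg\mathfrak p$.

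Suppose that $Z\subseteq X\subseteq\PP^N$ is cut out by forms $Q_i$ of degree $e_0$. For $y\in X(\KK)\setminus Z$ put
$$\lambda_{Z,v}(y)=-\log\frac{\max_i|Q_i(y)|_v}{\max_l|y_l|_v^{e_0}},\qquad m_S(Z,y)=\sum_{v\in S}\lambda_{Z,v}(y).$$
We use the following standard facts \cite{BG,Silverman}. Up to $O(1)$, the function $m_S(Z,\cdot)$ is non-negative, independent of choices, compatible with pullback, and additive on effective Cartier divisors. For such a divisor $E$ we have $m_S(E,y)\leq h_E(y)+O(1)$ off $E$, and in general
\begin{equation}\label{liouville}
m_S(Z,y)\leq e_0h_{\Osh(1)}(y)+O(1).
\end{equation}

\subsection{Approximation constants}\label{alpha}
Extend a place $v$ to $\overline{\KK}$ and let $d_v$ be the associated projective distance. As in \cite[\S 3]{Grieve}, $\alpha_x(L)$ is the infimum of the numbers $\gamma$ for which there is a sequence of distinct points $y_i\in X(\KK)$, of unbounded height, with
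$$d_v(x,y_i)\to0\quad\text{and}\quad h_L(y_i)\leq-\gamma\log d_v(x,y_i)+O(1).$$
Let $Z$ be the reduced closed point of $X$ under $x$. Its equations vanish at $x$, and the points of $Z_{\overline{\KK}}$ are Galois conjugate. Hence
\begin{equation}\label{point}
-\log d_v(x,y)\leq\lambda_{Z,v}(y)+O(1),\qquad\sigma_Z(L)=1/\rho_x(L).
\end{equation}

\subsection{Movable classes}
The next lemma is known; compare \cite{LX}.

\begin{lemma}\label{movable}
Let $Y$ be a smooth irreducible projective variety over an algebraically closed field of characteristic zero, and let $Y^\circ\subseteq Y$ be a dense open subset. Let $\gamma$ be a linear form on $\mathrm N^1(Y)_\RR$ which is non-negative on effective divisors. Then $\gamma$ is a limit of positive multiples of classes of irreducible curves meeting $Y^\circ$.
\end{lemma}

\begin{proof}
Let $n=\dim Y$; we may assume that $n\geq2$. After adding a small multiple of a complete intersection class, $\gamma$ is positive on all non-zero pseudoeffective classes. The volume then attains its maximum on the compact slice $\{\gamma=1\}$ of the pseudoeffective cone, at a big class $D$. By \cite[Theorem A]{BFJ} the volume is differentiable at $D$, with derivative $n\langle D^{n-1}\rangle$. So $\gamma$ is a positive multiple of $\langle D^{n-1}\rangle$. This positive intersection product is a limit of classes $\nu_*(A^{n-1})$, with $\nu\colon Y'\to Y$ birational and $A$ an ample $\QQ$-divisor on $Y'$. Now apply Bertini's theorem.
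\end{proof}

We write $\Har_k=1+\frac12+\dots+\frac1k$.

\section{Vojta's inequality over function fields}\label{witt}

\subsection{Reduction to a bound for canonical degrees}
Most of this section is devoted to the following statement.

\begin{theorem}\label{canonical}
Let $V$ be a smooth irreducible projective variety of dimension $n\geq1$ over $\kk$, $H$ a very ample divisor, and $B$ a smooth irreducible projective curve. For every $\epsilon>0$ there are a constant $c$ and a proper closed subset $V_\epsilon\subset V$ such that
$$\deg f^*K_V\leq\epsilon\deg f^*H+c$$
for all morphisms $f\colon B\to V$ with $f(B)\not\subseteq V_\epsilon$.
\end{theorem}

\begin{corollary}\label{ffvojta}
Vojta's inequality holds over every function field.
\end{corollary}

\begin{proof}
Suppose first that $\dim B=1$. The pair $(Y,E)$ is the generic fibre of a pair $(V,D)$ over $B$, with $V$ smooth and projective over $\kk$ and $D$ a simple normal crossings divisor. Points of $Y(\KK)$ are sections $f\colon B\to V$. Up to $O(1)$ the left side of \eqref{vojta} is
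\begin{equation}\label{lhs}
\deg f^*K_V+\sum_{b\in S}\ord_bf^*D,
\end{equation}
and $d=\deg f^*H$ is at most a constant multiple of $h_A$ plus $O(1)$.

We add an auxiliary coordinate, in the spirit of \cite{Vojta00}. Let $0<\epsilon\leq1$ and choose $N$ such that $N\epsilon H-D$ is ample. On $V^+=V\times\PP^1$ put $G=V\times\{0\}$ and $\mathfrak a=\mathcal I_D+\mathcal I_G^N$. Let $\nu\colon V'\to V^+$ be a log resolution of $\mathfrak a$ which is an isomorphism outside $D\cap G$, and write $\mathfrak a\Osh_{V'}=\Osh(-F)$. The pair $(V^+,D+G)$ is log canonical, so each exceptional prime divisor $P$ satisfies
$$\ord_PK_{V'/V^+}\geq\ord_P\nu^*D+\ord_P\nu^*G-1\geq\ord_P\nu^*D.$$
Since $F$ is exceptional and $F\leq\nu^*D$, we get $K_{V'/V^+}\geq F$.

Fix a non-constant $t\in\kk(B)$ vanishing on $S$. For $f(B)\not\subseteq D$, let $a=\lceil\epsilon d\rceil$ and let $f'\colon B\to V'$ lift $(f,\zeta t^a)$, where $\zeta\in\kk^\times$. As $\ord_bf^*D\leq Na$, we have $\ord_bf'^*F=\ord_bf^*D$ for $b\in S$. So \eqref{lhs} is at most $\deg f'^*K_{V'}+2a\deg t$. The degree of $f'$ for a fixed very ample divisor is at most $c'(d+a\deg t)$, with $c'$ independent of $f$. Apply Theorem \ref{canonical} to $V'$ with $\epsilon/c'$. The points of $V$ whose whole fibre in $V^+$ lies in the image of the exceptional set form a proper closed subset. If $f(B)$ is not in this subset, then $f'(B)$ is not in the exceptional set for general $\zeta$. Thus \eqref{lhs} is at most $(1+3\deg t)\epsilon d+O(1)$, as required.

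If $\dim B>1$, cut $B$ by $\dim B-1$ generic hyperplanes. This gives a smooth irreducible curve $B'$ over an algebraically closed extension $\kk'$ of $\kk$, and an inclusion $\KK\subset\KK'=\kk'(B')$. Each prime divisor $\mathfrak p$ meets $B'$ transversally in $\deg\mathfrak p$ points, all lying over the generic point of $\mathfrak p$. So heights and proximity functions of $\KK$-points may be computed over $\KK'$. Finally, a set of $\KK$-points which is not dense in $Y_{\KK'}$ is not dense in $Y$.
\end{proof}

\subsection{Witt vectors}\label{wittvectors}
Let $p$ be an odd prime, $\kappa=\overline{\mathbb F}_p$ and $k\geq0$. For a $\kappa$-algebra $A$, let $\WW(A)$ be the ring of Witt vectors $a=(a_0,\dots,a_k)=\sum_j\Ver^j[a_j]$. Recall that
\begin{equation}\label{wittrules}
[s]a=(sa_0,s^pa_1,\dots,s^{p^k}a_k),\qquad\Ver^i[s]\,\Ver^j[t]=\Ver^{i+j}[s^{p^j}t^{p^i}].
\end{equation}
In particular the $(k+1)$st power of the kernel of $\WW(A)\to A$ is zero.

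Let $A_0\subseteq A_1\subseteq\cdots$ be $\kappa$-subspaces of $A$ with $1\in A_0$ and $A_iA_j\subseteq A_{i+j}$. Then
$$\WW(A_\bullet)=\{a\in\WW(A) : a_j\in A_{jp^j}\text{ for all }j\}$$
is a subalgebra. It is closed under sums because the $j$th addition polynomial is isobaric of weight $p^j$, and then under products by \eqref{wittrules}. It maps onto $A_0$ with nilpotent kernel. Expanding $([a_0]-a)^{k+1}=0$ gives
\begin{equation}\label{divide}
[a_0]^{k+1}\in a\WW(A_\bullet)\qquad\text{for }a\in\WW(A_\bullet).
\end{equation}

\subsection{A zero estimate}
Let $u_j=(u_{j1},\dots,u_{jn})$, for $0\leq j\leq k$, be the coordinates on $\WW^n$, and give $u_{ji}$ the \emph{weight} $p^j$. For a field $\Omega\supseteq\kappa$, a point $y\in\WW(\Omega)^n$ and $Q\in\kappa[u_0,\dots,u_k]$, let $\ord_yQ$ be the least weight of a monomial of $Q(y+\eta)$, where $\eta\in\WW^n$ has indeterminate components. By \eqref{wittrules}, this is also the order in $s$ of $Q(y+[s]\eta)$.

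\begin{lemma}\label{zero}
Given integers $n,k,A$, there is an $A'$ such that the following holds for all large $p$. For every non-zero $Q\in\kappa[u_0,\dots,u_k]$ of weight at most $Ap^k$, there is a non-zero $Q_0\in\kappa[u_0]$ of degree at most $A'$ such that, for all $\Omega$ and $y$,
$$\ord_yQ>k(nk+1)p^k\quad\Longrightarrow\quad Q_0(y_0)=0.$$
\end{lemma}

\begin{proof}
We use induction on $k$; for $k=0$ take $Q_0=Q$. Infinitesimal translation in the $(k-1)$st Witt component gives the commuting, translation invariant derivations
$$\xi_i=\frac{\partial}{\partial u_{k-1,i}}-u_{k-1,i}^{p-1}\frac{\partial}{\partial u_{ki}}.$$
They are isobaric, so they lower $\ord_y$ by at most $p^{k-1}$. By Wilson's theorem, $\xi_i^p=\partial/\partial u_{ki}$.

The polynomials of degree at most $A$ in $u_k$ form a space of dimension $R=\binom{A+n}{n}$ over $\kappa(u_0,\dots,u_{k-1})$. Let $\mathcal M$ be the subspace spanned by all the $\xi^\beta Q$. It is already spanned by those with $|\beta|<R$, and we choose a basis $Q_1,\dots,Q_r$ among these. Now $\mathcal M$ is stable under the $\xi_i$, hence under the $\partial/\partial u_{ki}$. For $p>R$ it therefore contains $1$. By Cramer's rule, a non-zero maximal minor $Q'\in\kappa[u_0,\dots,u_{k-1}]$ of the coefficient matrix of the $Q_l$ lies in the ideal $(Q_1,\dots,Q_r)$. Its weight is at most $RAp^k$, and $\ord_yQ'\geq\ord_yQ-p^k$.

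Write $Q'=\sum_\beta u^\beta G_\beta^p$, where the entries of $\beta$ are less than $p$. For a maximal $\beta$ with $G_\beta\neq0$ we have $\partial^\beta Q'=\beta!\,G_\beta^p$. Any derivation of $\Omega[u_0,\dots,u_{k-1}]$ lowers $\ord_y$ by at most $p^{k-1}$, and $|\beta|<nkp$. Hence $G_\beta$ has weight at most $RAp^{k-1}$ and
$$\ord_yG_\beta\geq p^{-1}\ord_yQ-(nk+1)p^{k-1}.$$
Apply the induction hypothesis to $G_\beta$.
\end{proof}

\subsection{Charts and reductions}\label{charts}
In the setting of Theorem \ref{canonical}, choose a finite morphism $\varpi\colon V\to\PP^n$ with $\varpi^*\Osh(1)=H$. It is \'etale over $\mathbb A^n\setminus\{g=0\}$ for some non-zero polynomial $g$. The inverse image $U$ of this open set has \'etale coordinates $x=(x_1,\dots,x_n)$. Its complement is the support of the pullback $\Delta\sim(\deg g+1)H$ of the sum of $\{g=0\}$ and the hyperplane at infinity.

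Cover $V$ by finitely many affine charts $U'$, each with \'etale coordinates $x'$, a trivialization of $H$ and an equation $\delta$ for $\Delta$. Make the same choices for $B$, writing $t$ and $\Delta_B$ in place of $x$ and $\Delta$.

We spread out these data, and the finitely many others chosen in the proof of Lemma \ref{auxiliary}, over a finitely generated subring $R_0\subset\kk$, preserving all of their stated properties. A \emph{reduction} is the base change along a homomorphism from $R_0$ to the ring $W(\kappa)$ of untruncated Witt vectors, for some odd $p$. \emph{All constants below are independent of the reduction, and in particular of $p$.}

Let $\partial^{[\beta]}$ denote the divided derivatives with respect to $x$. Formal inversion of the Taylor series of $x$ in terms of $x'$, carried out over $R_0$, gives a constant $c_0$ with
\begin{equation}\label{taylorpoles}
\partial^{[\beta]}x'\in\delta^{-c_0|\beta|}\Osh(U')^n.
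\end{equation}
If two points $y_1,y_2$ of $U\cap U'$ agree modulo a nilpotent ideal, then
\begin{equation}\label{taylor}
x'(y_1)=\sum_\beta(\partial^{[\beta]}x')(y_2)\,\bigl(x(y_1)-x(y_2)\bigr)^\beta .
\end{equation}

\subsection{Witt jets}
Fix a reduction. By \'etaleness, a $\WW(A)$-point $y$ of $U$ amounts to an $A$-point of $U_\kappa$ together with the remaining components $u_1,\dots,u_k$ of $x(y)$. These are the $p$-jets of Buium \cite{Buium}, taken modulo $p$. On $U'$ we have coordinates $u'_1,\dots,u'_k$ in the same way. For $j\geq1$, give $u_{ji}$ and $u'_{ji}$ the \emph{degree} $jp^j$.

\begin{lemma}\label{transition}
On $(U\cap U')_\kappa$ the coordinate $u'_{ji}$ is a polynomial in $u$ of degree at most $jp^j$, of the form
$$u'_{ji}=\sum_l(\partial x'_i/\partial x_l)^{p^j}u_{jl}+(\text{a polynomial in }u_1,\dots,u_{j-1}).$$
The same holds for any two systems of \'etale coordinates. Moreover $u'_{ji}\in\delta^{-c_1p^j}\Osh(U'_\kappa)[u]$, with $c_1$ depending only on $k$ and the fixed data.
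\end{lemma}

\begin{proof}
Filter $A=\Osh((U\cap U')_\kappa)[u]$ by degree. The coordinates $x(y_1)$ of the universal point $y_1$ lie in $\WW(A_\bullet)$. By \'etale lifting $y_1$ is a $\WW(A_\bullet)$-point, which gives the degree bound. The displayed form follows from \eqref{taylor} and \eqref{wittrules}, since the image of $\Ver^j$ has square zero modulo that of $\Ver^{j+1}$.

For the last claim, let $y_2$ be the $\WW(\Osh(U'_\kappa))$-point of $U'$ above the identity with $x'(y_2)=[x']$. Only terms with $|\beta|\leq k$ occur in \eqref{taylor}. By \eqref{divide}, $[\delta]^{k+1}/\delta(y_2)$ has components in $\Osh(U'_\kappa)$. So a bounded power of $[\delta]$ carries each factor of each term into $\WW(\Osh(U'_\kappa)[u])$. Now use \eqref{wittrules}.
\end{proof}

Thus the polynomials of degree at most $m$ form a vector bundle $\mathcal E_m$ on $V_\kappa$. It has a filtration with quotients $\bigotimes_{j=1}^k\operatorname{Sym}^{e_j}(\mathrm{Fr}^{j*}\Omega^1_{V_\kappa})$, where $\sum_jjp^je_j\leq m$ and $\mathrm{Fr}$ is the absolute Frobenius.

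\begin{lemma}\label{auxiliary}
Let $0<\epsilon\leq1$. There are $k\geq1$ and $\Lambda_0$ such that, for every reduction and every $m\geq\Lambda_0p^k$, the bundle $\mathcal E_m\otimes\mathcal L$ has a non-zero section for some
$$\mathcal L=\Osh(M_1H-MK_V),\qquad\frac{m}{2(nk+1)}\leq M\leq m,\quad0\leq M_1\leq\epsilon M.$$
\end{lemma}

\begin{proof}
We follow the averaging argument of \cite{Demailly}. Choose a birational morphism $\nu\colon V'\to V$, with $V'$ smooth and projective, such that $\nu^*\Omega^1_V$ has a filtration with line bundle quotients $L_1,\dots,L_n$. Then $\nu^*K_V=\sum_iL_i$. Choose $H'$ ample on $V'$ and $q\geq1$ with $q\nu^*H-H'$ effective. Put
$$M=\lfloor m\Har_k/(nk+1)\rfloor,\qquad M'=\lfloor\epsilon M/q\rfloor,\qquad M_1=qM'.$$
It suffices to find a section of $\mathcal F=\nu^*\mathcal E_m(M'H'-M\nu^*K_V)$. This bundle is filtered by line bundles, one for each monomial $\prod u_{ji}^{e_{ji}}$ of degree at most $m$, namely
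$$M'H'+\sum_i(r_i-M)L_i,\qquad r_i=\sum_jp^je_{ji}.$$
The number $h^0(\mathcal F)$ is at least the sum of $h^0-h^1$ over these line bundles.

Express $H'$ and the $L_i$ in terms of finitely many very ample divisors $A_l$. Restriction to smooth members of the $|A_l|$ and induction on the dimension show that each $h^i(\sum_la_lA_l)$ changes by $O((1+|a|)^{n-1})$ when one $a_l$ changes by $1$. Only finitely many subvarieties are involved, so this is uniform in the reduction. Together with Serre vanishing over $R_0$, it shows that for large $M'$ each of our line bundles has
\begin{equation}\label{morse}
h^0-h^1\geq\frac{M'^{\,n}}{2\,n!}-c\,\varrho\,(M'+\varrho)^{n-1},\qquad\varrho=\sum_i|r_i-M|,
\end{equation}
with $c$ independent of $k$.

As $m/p^k\to\infty$, the vector $\xi=(jp^je_{ji}/m)$ equidistributes, uniformly in $p$, in the simplex $\{\xi_{ji}\geq0,\ \sum\xi_{ji}\leq1\}$. Also $r_i/m=\sum_j\xi_{ji}/j$. A uniform point of this simplex is $(X_{ji}/\Sigma)$, where the $X_{ji}$ are all but one of $nk+1$ independent standard exponential variables with sum $\Sigma$; this point is independent of $\Sigma$. The variable
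$$\Sigma\cdot\Bigl(\sum_j\frac{\xi_{ji}}{j}-\frac{\Har_k}{nk+1}\Bigr)$$
is a linear combination of the exponentials whose coefficients have sum $0$ and sum of squares at most $\pi^2/6$. By the Marcinkiewicz-Zygmund inequality its $L^n$ norm is bounded independently of $k$. The $L^n$ norm of $\Sigma$ is at least $nk+1$. So the $L^n$ norm of $\varrho/M'$ tends to a limit which is $O(1/(\epsilon\Har_k))$. Choosing first $k$ and then $\Lambda_0$ large makes the average of the right side of \eqref{morse} positive.
\end{proof}

\subsection{Vanishing along curves}
Let $P$ be a section given by Lemma \ref{auxiliary}. On $U$ we trivialize $\mathcal L$ by means of $dx_1\wedge\dots\wedge dx_n$ and the hyperplane at infinity, so that $P$ becomes a polynomial $P_U\in\Osh(U_\kappa)[u]$.

Let $f\colon B\to V$ be a morphism over $W(\kappa)$ whose special fibre meets $U$, and put $\Omega=\kappa(B_\kappa)$. Let $b$ be the $\WW(\Omega)$-point of $B$ above the generic point of $B_\kappa$ with $t(b)=[t]$, and put $y=f(b)$. Let $y_s$ be the $\WW(\Omega[\eta][[s]])$-point of $U$ which reduces to $y$ at $s=0$ and satisfies $x(y_s)=x(y)+[s]\eta$. Let $w$ be the order in $s$ of $P_U(y_s)$.

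\begin{lemma}\label{order}
If $w<\infty$ then, with $c_2=c_0(k+1)$,
$$\deg f^*\mathcal L+c_1m\deg\Delta_B+c_2w\deg f^*\Delta\geq0.$$
\end{lemma}

\begin{proof}
A non-zero coefficient of a monomial $s^w\eta^\beta$ in $P_U(y_s)$ defines a rational section $\varphi$ of $f^*\mathcal L$ on $B_\kappa$. We bound its pole at a closed point $z$. Choose a chart $U'$ containing $f(z)$, and filter $\Omega$ by
$$\Omega_i=\{a : \ord_za\geq-c_1i\ord_z\Delta_B\}.$$
By Lemma \ref{transition} for $B$, with $u=0$, and by \'etale lifting, $b$ is a point of $B$ with values in the local ring $\WW(\Omega_\bullet)$. Hence $y$ is a $\WW(\Omega_\bullet)$-point of $U'$.

Let $\delta_0=\delta\circ f\in\Omega_0$, write $s=\delta_0^{c_2}s'$, and put $A_i=\Omega_i[\eta][[s']]$. By \eqref{divide}, $[s]\in\delta(y)^{c_0}[s']\WW(A_\bullet)$. Then \eqref{taylorpoles} and \eqref{taylor}, applied modulo each power of $s$, show that $x'(y_s)$ has entries in $\WW(A_\bullet)$. So $y_s$ is a $\WW(A_\bullet)$-point of $U'$. In the trivialization of $\mathcal L$ on $U'$, the value $P(y_s)$ therefore lies in $A_m$. Reading off the coefficient of $s^w$ gives
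$$\ord_z\varphi\geq-c_1m\ord_z\Delta_B-c_2w\ord_zf^*\Delta.$$
Now sum over $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canonical}]
Let $0<\epsilon\leq1$ and take $k$ from Lemma \ref{auxiliary}. Call $f$ \emph{bad} if it meets $U$ and
$$\deg f^*K_V>2\epsilon\deg f^*H+2(nk+1)c_1\deg\Delta_B.$$
We show that all bad maps land in one hypersurface.

First work in a reduction. Lemma \ref{order} shows that a bad map whose special fibre meets $U$ has
$$w\geq\epsilon_1m,\qquad\epsilon_1=\frac{\epsilon}{2(nk+1)c_2(\deg g+1)}.$$
Fix an integer $\Lambda\geq\Lambda_0$ with $\epsilon_1\Lambda>k(nk+1)$, and take $m=\Lambda p^k$. By Lemma \ref{transition}, the coefficients of $P_U$ are sections of $\Osh(c_3m\Delta)$ for a constant $c_3$. The norm of $g^{c_3m}P_U$ under $\varpi$ is thus a non-zero polynomial $Q\in\kappa[u_0,\dots,u_k]$, where $u_0=x$, of weight at most $Ap^k$ with $A$ independent of the reduction. It is divisible by $P_U$ in $\Osh(U_\kappa)[u]$, so $\ord_{x(y)}Q\geq w$. For large $p$, Lemma \ref{zero} now gives one non-zero polynomial $Q_0$, of degree at most $A'$, which vanishes on the special fibre of $\varpi\circ f$ for all such bad maps $f$.

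Return to $\kk$, and suppose that no non-zero polynomial of degree at most $A'$ vanishes on $\varpi\circ f$ for all bad $f$. Then there are finitely many bad maps $f_l$ and points $b_l$, with $f_l(b_l)\in U$, such that the matrix evaluating the monomials of degree at most $A'$ at the points $\varpi f_l(b_l)$ is invertible. Enlarge $R_0$ to a finitely generated ring $R$, smooth over $\ZZ$, over which all of this is defined and remains true. For all large $p$, Hensel's lemma gives a homomorphism $R\to W(\overline{\mathbb F}_p)$. The polynomial $Q_0$ of this reduction contradicts the invertibility of the matrix.
\end{proof}

\section{Degenerating rational curves}\label{local}

In this section and the next, $\kk$ denotes any algebraically closed field of characteristic zero. We consider $Z\subseteq X\subseteq\PP^N_\kk$, both cut out as schemes by forms of degree $e_0$, and we assume that $Z$ contains no rational curve. Let $I$ be the space of forms of degree $e_0$ vanishing on $Z$, and put $\sigma=\sigma_Z(\Osh(1))$.

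Let $\Omega\supset\kk$ be an algebraically closed field with a non-trivial absolute value which is trivial on $\kk$ and has residue field $\kk$. We write $\|\cdot\|$ for the maximum norm on vectors and on the coefficients of polynomials.

\begin{proposition}\label{resultant}
Let $F=(F_0,\dots,F_N)$ be binary forms of degree $e$ over $\Omega$, without common zero, which define a morphism $\PP^1_\Omega\to X_\Omega$. Suppose that $\|F\|=1$ and that the reduction of $F$ defines the constant map to a point $x\in Z(\kk)$. Put
$$\lambda=-\log\max_{Q\in I}\|Q(F)\|.$$
Let $\ell_0,\ell_1$ be linear forms over $\kk$ such that $\ell_0(x)\neq0$ and the resultant $R$ of $\ell_0(F)$ and $\ell_1(F)$ is non-zero. Then
$$e\lambda\leq-\sigma\log|R|.$$
\end{proposition}

\begin{proof}
Choose coordinates with $x=[1:0:\dots:0]$ and $\ell_0=X_0$. Then $\|F_0\|=1$ and $\|F_i\|<1$ for $i\geq1$. We have $|R|=\prod_\zeta|\ell_1(F(\zeta))|$, where $\zeta$ runs over the $e$ roots of $F_0$, represented by vectors of norm $1$. So it suffices to prove that
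\begin{equation}\label{rootbound}
\lambda\leq-\sigma\log\|F(\zeta)\|
\end{equation}
for each root. After an isometric linear change of variables we may regard the $F_i$ as polynomials in one variable $T$, with $\zeta=0$.

For a closed disc $D=D(a,r)$ and a polynomial $G$, let $|G|_D$ be the Gauss norm on $D$ and let $n(G,D)$ be the number of zeros in $D$. The right derivative of $\log|G|_{D(a,r)}$ with respect to $\log r$ is $n(G,D(a,r))$. Call $D$ \emph{collapsed} if $|F_i|_D<|F_0|_D$ for all $i\geq1$. The unit disc is collapsed, while small discs around a root of $F_0$ are not.

For each root $a$ of $F_0$ with $|a|\leq1$, let $r_a\in(0,1)$ be the largest radius $r\leq1$ for which $D(a,r)$ is not collapsed, and put $D_a=D(a,r_a)$. The number $r_a$ lies in the value group. By maximality, any two of the $D_a$ are equal or disjoint, and $D_a\subseteq D(0,r)$ whenever $|a|\leq r$ and $r_0\leq r\leq1$.

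On $D_a$ we have $|F_0|_{D_a}=\max_{i\geq1}|F_i|_{D_a}$. Rescale $D_a$ to the unit disc, divide $F$ by a scalar of this absolute value, and reduce. We obtain polynomials $\overline F_i$ over $\kk$ with $\deg\overline F_0=n(F_0,D_a)$ and with $\overline F_i\neq0$ for some $i\geq1$. Slightly larger discs are collapsed, so $\deg\overline F_i<\deg\overline F_0$ for all $i\geq1$. Thus $\overline F$ defines a non-constant morphism
$$\phi_a\colon\PP^1_\kk\to X,\qquad\phi_a(\infty)=x,\qquad\deg\phi_a^*\Osh(1)\leq n(F_0,D_a).$$

The image of $\phi_a$ is not in $Z$. So a general $Q\in I$ has, for every $a$, the properties that $Q(\overline F)\neq0$ and that $Q(\overline F)/\overline F_0^{e_0}$ vanishes at $\infty$ to order exactly $\ord_\infty\phi_a^{-1}(Z)$. By the definition of $\sigma$, it follows that
$$|Q(F)|_{D_a}=|F_0|_{D_a}^{e_0},\qquad e_0\,n(F_0,D_a)-n(Q(F),D_a)\leq\sigma\,n(F_0,D_a).$$
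Let $D=D(0,r)$ with $r_0\leq r\leq1$. The distinct discs $D_a\subseteq D$ are disjoint and contain all the zeros of $F_0$ in $D$. Summing over them gives
$$e_0\,n(F_0,D)-n(Q(F),D)\leq\sigma\,n(F_0,D).$$
Integrate this against $dr/r$ from $r_0$ to $1$. Since $\|F_0\|=1$ and $|Q(F)|_{D_0}=|F_0|_{D_0}^{e_0}$, the result is
$$-\log\|Q(F)\|\leq-\sigma\log|F_0|_{D_0}.$$
The left side is at least $\lambda$, and $\|F(0)\|\leq\max_i|F_i|_{D_0}=|F_0|_{D_0}$. This proves \eqref{rootbound}.
\end{proof}

\section{Jets and bend-and-break with contact}\label{jets}

Here we prove Theorem \ref{geometric}. Replacing $L$ by a power, we adopt the setting of \S\ref{local}, with $L=\Osh(1)|_X$. Put $n=\dim Y$ and $\Sigma=f^{-1}(\bigcup_jE_j)$. We may assume that $\Sigma\neq\emptyset$.

\subsection{A preliminary cover}
Replace $C$ by a cyclic cover of large and divisible degree which is totally ramified over $\Sigma$. This multiplies all degrees by the same number and does not change $\#\Sigma$. So we may assume that each $\theta_j$ times the order of contact of $f$ with any component of $E_j$, at any point, is an integer, and that
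\begin{equation}\label{negative}
\tau:=-\deg f^*\Bigl(K_Y+\sum_j\theta_jE_j\Bigr)-n\,\#\Sigma>0.
\end{equation}
Put $d=\deg f^*\pi^*L$ and $\FF=\kk(C)$, and let $\mathbf x\in\FF^{N+1}$ be homogeneous coordinates of $\pi f$.

For a place $v$ of a finite extension $\FF'/\FF$ lying over $b\in C$, let $|\cdot|_v$ extend $\exp(-\ord_b)$, and let $n_v$ be the ramification index divided by $[\FF':\FF]$. The product formula holds with the weights $n_v$, and $\sum_vn_v\log\|\mathbf x\|_v=d$.

\subsection{Framed jets}
A \emph{framed $k$-jet} over a field $\FF'\supseteq\FF$ consists of
\begin{itemize}
\item a point $\gamma\in Y(\FF'[T]/T^{k+1})$ with $\gamma(0)=f$; and
\item a vector $F$ of polynomials in $\FF'[T]$ of degree at most $k$, with $F(0)=\mathbf x$, which gives homogeneous coordinates of $\pi\gamma$.
\end{itemize}

For $b\in C$ choose a uniformizer $z$, an index $l$ with $|x_l|_b=\|\mathbf x\|_b$, and \'etale coordinates $y_1,\dots,y_n$ at $f(b)$ which include equations for the components of $\sum_jE_j$ through $f(b)$. Put
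$$a_{b,i}=\begin{cases}0&\text{if }b\notin\Sigma,\\ 1+\theta_j\ord_by_i(f)&\text{if $b\in\Sigma$ and $y_i$ defines a component of $E_j$ at $f(b)$,}\\ 1&\text{otherwise.}\end{cases}$$
Define $w_i=\sum_{j=1}^kw_{ij}T^j$ by
\begin{equation}\label{coordinates}
F_l=x_l(1+w_0),\qquad y_i(\gamma)=y_i(f)+z^{a_{b,i}}w_i\quad(1\leq i\leq n).
\end{equation}
The $w_{ij}$ are coordinates on the affine space of framed jets, and we give $w_{ij}$ degree $j$. For $b\notin\Sigma$, the ring $\Osh_{C,b}[w_{ij}]$ does not depend on the choices. Hence these rings, for all $b$, are the stalks of a sheaf of graded $\Osh_C$-algebras $\mathcal A=\bigoplus_m\mathcal A_m$.

The bundle $\mathcal A_1$ has rank $n+1$. It is an extension of $\Osh_C$ by the modification of $f^*\Omega^1_Y$ with local basis $z^{-a_{b,i}}dy_i$. So $\deg\mathcal A_1=-\tau$ by \eqref{negative}. Changes of coordinates are given by power series in $w_0,\dots,w_n$ without constant term. Therefore $\mathcal A_m$ has a filtration with quotients $\bigotimes_j\operatorname{Sym}^{e_j}\mathcal A_1$, where $\sum_jje_j=m$.

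Consider a framed jet over a finite extension $\FF'$ whose coordinates $w_{ij}$ are not all zero. For $v$ over $b$, use the coordinates at $b$ to define
$$r_v=\max_{i,j}|w_{ij}|_v^{1/j}.$$

\begin{lemma}\label{smalljet}
For every $k\geq1$ there is such a jet with
$$\sum_vn_v\log r_v<-t,\qquad t=\frac{\tau\Har_k}{2(n+1)k}.$$
\end{lemma}

\begin{proof}
As $m\to\infty$ through multiples of $k!$, each of the $(n+1)k$ variables accounts, on average, for an equal share of the degree of a monomial of degree $m$. So the average number of factors of such a monomial is asymptotic to $m\Har_k/k$. By the filtration, the slope of $\mathcal A_m$ is asymptotic to $-2tm$.

Let $\Phi$ be the class of a fibre of $\operatorname{Proj}\mathcal A\to C$. By Riemann-Roch, the $\QQ$-Cartier class $\Osh(1)+t\Phi$ has negative top self-intersection. By Kleiman's theorem it is negative on some irreducible curve $C'$. This curve dominates $C$, because $\Osh(1)$ is relatively ample. Its generic point is represented by a non-zero framed jet over a finite extension of $\FF$. For sufficiently divisible $m$, the monomials of degree $m$ generate $\Osh(m)$, and their largest absolute value at $v$ is $r_v^m$. Hence
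$$\sum_vn_v\log r_v=\frac{\Osh(1)\cdot C'}{\Phi\cdot C'}<-t.\qedhere$$
\end{proof}

\subsection{The jet is a rational curve}
Since $\Har_k\to\infty$, we can fix $k$ with $e_0d/t\leq k$. Take a jet $(\gamma,F)$ as in Lemma \ref{smalljet}. For $G=\sum_jG_jT^j$ put $\|G\|_v=\max_j|G_j|_vr_v^{-j}$. This norm is multiplicative on $\FF'[T]$ and does not increase under truncation, and $\|w_i\|_v\leq1$. By \eqref{coordinates} and Taylor's formula, every $g\in\Osh_{Y,f(b)}$ satisfies
\begin{equation}\label{regular}
\|g(\gamma)-g(f)\|_v\leq1,\quad\text{with strict inequality if }b\in\Sigma.
\end{equation}
As $F_i\equiv x_l(1+w_0)\,(X_i/X_l)(\pi\gamma)$ modulo $T^{k+1}$, we get $\|F\|_v=\|\mathbf x\|_v$ for all $v$.

Apply the product formula to a non-zero coefficient of $T^j$ in $F$. It gives $0\leq d-jt$, so $\deg F\leq d/t$. Hence $\deg Q(F)\leq k$ for every form $Q$ of degree $e_0$. In particular $F$ satisfies the equations of $X$ exactly, and not merely modulo $T^{k+1}$.

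The resulting map $\PP^1_{\FF'}\to X_{\FF'}$ is not constant. For otherwise $\gamma$ would be constant, since $\pi$ is unramified at the generic point of $f(C)$. Then $F=(1+w_0)\mathbf x$, where $w_0\neq0$ is independent of $b$. A non-zero coefficient of $w_0$ would satisfy $|w_{0j}|_v\leq r_v^j$ for all $v$, against the product formula.

Now let $v$ lie over $b\in\Sigma$. By \eqref{regular},
\begin{equation}\label{collapse}
\|\ell(F)\|_v<\|F\|_v\quad\text{for every linear form $\ell$ over $\kk$ vanishing at $\pi f(b)$.}
\end{equation}
If $y_i$ defines a component of $E_j$, then \eqref{coordinates} gives $\|y_i(\gamma)\|_v\leq|y_i(f)|_v^{\theta_j}$. For $Q\in I$, the function $\pi^*(Q/X_l^{e_0})$ is divisible by a local equation of $\sum_j\mu_jE_j$. Since $Q(F)$ is equal to its truncation, we conclude that
\begin{equation}\label{contact}
-\log\frac{\|Q(F)\|_v}{\|F\|_v^{e_0}}\geq\lambda_b:=\sum_j\theta_j\mu_j\ord_bf^*E_j\qquad(Q\in I).
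\end{equation}

\subsection{The resultant}
Divide $F$ by the greatest common divisor $G$ of its entries. This preserves \eqref{collapse} and \eqref{contact}. Since $\|G\|_v\geq|G(0)|_v$ and $G(0)\neq0$, the new vector satisfies $\sum_vn_v\log\|F\|_v\leq d$. Let $e\geq1$ be its degree.

Choose general linear forms $\ell_0,\ell_1$ over $\kk$. Then $\ell_0$ does not vanish at any point of $\pi f(\Sigma)$, and the resultant $R$ of $\ell_0(F)$ and $\ell_1(F)$, as forms of degree $e$, is non-zero. For each $v$, extend $|\cdot|_v$ to $\overline{\FF}$ and choose $\varrho,c\in\overline{\FF}$ with $|\varrho|_v=r_v$ and $|c|_v=\|F\|_v$. The vector $c^{-1}F(T/\varrho)$ has coefficient norm $1$. Its resultant $R_v$ satisfies
$$|R_v|_v\leq1,\qquad R=c^{2e}\varrho^{e^2}R_v.$$
The product formula for $R$ gives
$$-\sum_vn_v\log|R_v|_v=2e\sum_vn_v\log\|F\|_v+e^2\sum_vn_v\log r_v\leq2ed.$$
For $v$ over $b\in\Sigma$, Proposition \ref{resultant} applies by \eqref{collapse}, and with \eqref{contact} it yields $e\lambda_b\leq-\sigma\log|R_v|_v$. Multiplying by $n_v$ and summing, we obtain $\sum_{b\in\Sigma}\lambda_b\leq2\sigma d$. This is the conclusion of Theorem \ref{geometric}. \qed

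\section{Proof of main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Vojta's inequality holds over $\KK$, by hypothesis or by Corollary \ref{ffvojta}. Write $\sigma=\sigma_Z(L)$ and suppose that the theorem fails. Then there are points $y_i\in X(\KK)\setminus Z$ with
$$m_S(Z,y_i)-(2\sigma+\epsilon)h_L(y_i)\to\infty.$$
By \eqref{liouville}, $h_i:=h_L(y_i)\to\infty$.

Let $X'\subseteq X$ be a minimal closed subset containing infinitely many of the $y_i$, and discard the other terms. Each proper closed subset of $X'$ contains only finitely many terms. So $X'$ is geometrically irreducible, of positive dimension, and not contained in $Z$. Let $\pi\colon Y\to X'$ be a log resolution of $Z\cap X'$ over $\KK$, and write $\pi^{-1}(Z)=\sum_j\mu_jE_j$. Dropping finitely many terms, we regard the $y_i$ as points of $Y$.

Since $\pi^*L$ is big, $h_D(y_i)=O(h_i)$ for every divisor $D$ on $Y$. If $D$ is numerically trivial then $h_D(y_i)=o(h_i)$, because $A\pm qD$ is ample for every ample $A$ and every integer $q$. After passing to a subsequence, the limits
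$$\gamma(D)=\lim_i\frac{h_D(y_i)}{h_i},\qquad m_j=\lim_i\frac{m_S(E_j,y_i)}{h_i}$$
therefore exist for all $D$ and $j$. The form $\gamma$ is non-negative on effective divisors. By averaging Galois conjugates, it extends to a linear form on $\mathrm N^1(Y_{\overline{\KK}})_\RR$ with the same property. From \S\ref{heights}, the choice of the $y_i$, and \eqref{vojta} with $E=\sum_jE_j$, we have
$$\gamma(\pi^*L)=1,\qquad0\leq m_j\leq\gamma(E_j),\qquad\sum_j\mu_jm_j\geq2\sigma+\epsilon,\qquad\gamma(K_Y)+\sum_jm_j\leq0.$$

Put $\theta_j=0$ if $m_j=0$. Otherwise choose a rational $\theta_j\in[0,1]$ such that $\theta_j\gamma(E_j)$ is slightly smaller than $m_j$. Since some $m_j$ is positive, we obtain
$$\gamma\Bigl(K_Y+\sum_j\theta_jE_j\Bigr)<0,\qquad\sum_j\theta_j\mu_j\gamma(E_j)>2\sigma\gamma(\pi^*L).$$
Both inequalities are strict and homogeneous in $\gamma$. By Lemma \ref{movable} they hold for the class of an irreducible curve in $Y_{\overline{\KK}}$ which lies neither in $\pi^{-1}(Z)$ nor in the exceptional locus of $\pi$. The normalization of this curve contradicts Theorem \ref{geometric}, applied over $\overline{\KK}$.
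\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\gamma$ and $\{y_i\}$ be as in \S\ref{alpha}; then $\gamma>0$. By \eqref{point} and Theorem \ref{main},
$$h_L(y_i)\leq\gamma\bigl(2/\rho_x(L)+\epsilon\bigr)h_L(y_i)+O(1)$$
for every $\epsilon>0$. The heights are unbounded, so $\gamma\geq\rho_x(L)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The lower bound is Corollary \ref{cor1}. For the upper bound, let $\phi\colon\PP^1\to X$ have $L$-degree $d>0$, with $\phi(0)=x$ and $\ord_0\phi^{-1}(x)=\mu$. It is defined over a finite extension $\FF$. The point $0\in\PP^1(\FF)$ has approximation constant $1$ for $\Osh(1)$. Over number fields this is \cite[Lemma 2.13]{MR}; over the function field of a curve, take the reciprocals of functions whose only pole is at the given place. Applying $\phi$ to approximating sequences gives $\alpha_{x,\FF}(L)\leq d/\mu$.
\end{proof}

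\section{Smooth points and examples}\label{examples}

\subsection{Smooth points}
If an exceptional set is allowed and $x$ is smooth, no singular branches are needed. We record the resulting counterpart of \cite[Theorem 1.1]{Grieve}. It is a direct combination of \eqref{vojta} with known results.

\begin{proposition}
Let $\KK$ be as in Theorem \ref{main}, let $X$ be geometrically irreducible of dimension $n\geq1$, and let $x\in X(\overline{\KK})$ be a smooth point. Let $\ell\in(0,\infty]$ be the least $L$-degree of a rational curve in $X_{\overline{\KK}}$ through $x$. Then either $\alpha_x(L)\geq\frac{n}{n+1}\ell$, or $\alpha_x(L)$ is computed on a proper closed subset of $X$.
\end{proposition}

\begin{proof}
Let $Y\to X$ be a resolution which is an isomorphism near $x$. We claim that $K_Y+\frac{n+1}{\ell}L$ is pseudoeffective. If not, it is negative on a covering family of curves $C$, by \cite{BDPP}. By the main theorem of \cite{JLR}, each point of such a curve lies on a rational curve of $L$-degree at most $(n+1)(L\cdot C)/(-K_Y\cdot C)<\ell$. Specialization gives a rational curve of degree less than $\ell$ through $x$, which is absurd.

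Let $Z$ be the closed point under $x$, and apply \eqref{vojta} to the blow-up of $Y$ at $Z$ and its exceptional divisor. Outside a proper closed subset depending on $\epsilon$,
$$n\,m_S(Z,y)\leq-h_{K_Y}(y)+\epsilon h_L(y)+O(1)\leq\Bigl(\frac{n+1}{\ell}+2\epsilon\Bigr)h_L(y)+O(1).$$
The assertion now follows from \eqref{point}.
\end{proof}

\subsection{Example: the factor $2$ is sharp}\label{ex1}
Let $\KK=\kk(t)$, let $v$ be the place $t=0$, and take
$$X=(\PP^1)^n,\qquad L=\Osh(1,\dots,1),\qquad x=(\sqrt{1+t},0,\dots,0).$$
Then $\rho_x(L)=1$. The Pad\'e approximants to $\sqrt{1+t}$ give $\alpha_x(L)\leq\frac12$, so equality holds in Corollary \ref{cor1}.

\subsection{Example: a constant not computed on a curve}\label{ex2}
With the same $\KK$ and $v$, let $\xi=(1+t)^{1/3}\in\kk[[t]]$, $x=[1:\xi:\xi^2]\in\PP^2$ and $L=\Osh(1)$. A triple of polynomials of degree at most $d$ has $3d+3$ coefficients, and being proportional to $x$ modulo $t^m$ imposes $2m$ linear conditions. Hence $\alpha_x(L)\leq\frac23$.

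A geometrically irreducible curve $C$ over $\KK$ with multiplicity $\mu$ at $x$ has the same multiplicity at the three conjugates of $x$, and these are not collinear. Intersecting with the line through two of them gives $\deg C\geq2\mu$. So $\alpha_x(L|_C)\geq1$, by Corollary \ref{cor1}. Thus $\alpha_x(L)$ is not computed on any curve, although it lies between $\frac12\rho_x(L)=\frac12$ and $\rho_x(L)=1$.

\subsection{Example: rational curves inside $Z$}\label{ex3}
Let $A\subset\PP^2_\kk$ be a smooth cubic with origin $o$ and coordinates $a_0,a_1,a_2$. Let $\KK=\kk(A)$ and $S=\{o\}$, and put
$$X=A\times\PP^2,\qquad Z=\{a_0x_0+a_1x_1+a_2x_2=0\},\qquad L=\Osh(1,5).$$
A rational curve not contained in $Z$ has contact at most $\frac15$ of its $L$-degree. We show that the coefficient in Theorem \ref{main} is nevertheless at least $\frac37>\frac25$.

The kernel of $\Osh_A^3\to\Osh_A(1)$ is stable of slope $-\frac32$. Indeed, a line subbundle of degree at least $-1$ would have a globally generated dual of degree at most $1$. It would then be trivial, and would give a linear relation among the $a_i$.

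Let $l$ be odd, let $P=[l]\in A(\KK)$, and put $d=(3l^2-1)/2$. There is a non-zero $\mathbf x\in\mathrm H^0(A,\Osh(d\,o))^3$ such that $\sum_ia_i(P)x_i$ vanishes at $o$ to order at least $3d-1$. This section is not zero, because the pullback of the kernel under $[l]$ is semistable of slope $-3l^2/2<-d$. If the $x_i$ have a common zero of order $q$ at $o$, then $y=(P,[\mathbf x])$ satisfies
$$3l^2\leq h_L(y)\leq7d+1-5q,\qquad m_S(Z,y)\geq3d-1-q+O(1).$$
Hence $m_S(Z,y)\geq\frac37h_L(y)+O(1)$ along a sequence of unbounded height.

\end{document}
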